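\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cc}{\mathsf c}
\newcommand{\se}{\mathsf e}
\newcommand{\sr}{\mathsf r}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Fluctuations of the empirical measure in Wasserstein distance:\\ the limit law in dimension three}
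\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the limit law of the Wasserstein cost $W_p^p$ between the uniform distribution on the three-dimensional torus and the empirical measure of $n$ independent points, for every $p>1$. The fluctuations around the mean have exact order $n^{-(p+1)/3}$ and are not Gaussian. More precisely, the centred and normalised cost is equivalent in $\mathbb L^2$ to a multiple of a degenerate $U$-statistic which does not depend on $p$. The multiple is determined by the effective conductivity of the optimal allocation of Lebesgue measure to a Poisson process.
\end{abstract}

\section{Introduction}

Let $X_1,\dots,X_n$ be independent random variables with common distribution $\mu$ on a metric space $(E,d)$, and let $\mu_n=n^{-1}\sum_i\delta_{X_i}$. For $p\ge1$, the quality of the approximation of $\mu$ by $\mu_n$ is measured by
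$$
W_p^p(\mu_n,\mu)=\inf_\pi\int d(x,y)^p\,\pi(dx,dy),
$$
where $\pi$ ranges over the couplings of $\mu$ and $\mu_n$. Any inference based on this random variable requires answers to three questions: how large is it, how far does it stray from its mean, and what is the law of the deviation?

The first question is well understood. For the uniform distribution in dimension $d\ge3$, the mean has order $n^{-p/d}$ and converges after normalisation \cite{Tal,BB,GT}. Fournier and Guillin \cite{FG} proved deviation inequalities in $\R^d$, and Dedecker, Fischer and Michel \cite{DFM} extended them to Polish spaces, with the covering dimension of the support in place of $d$. These inequalities take effect at the level of the mean or above it, so they do not see the fluctuations.

Around the mean, the method of bounded differences gives concentration at the scale $n^{-1/2}$ \cite{WB}. This is the right scale when $\mu_n$ is compared with a measure $\nu\ne\mu$, but the corresponding central limit theorem \cite{dBL} degenerates when $\nu=\mu$. On the line, limit laws follow from the representation by distribution functions \cite{dBGM}. For the quadratic cost on the flat torus, the fluctuations were recently obtained by Feng and Mordant \cite{FM} in dimensions two to four, and by Feng \cite{F} in higher dimensions. For $p\ne2$ and $d\ge3$ there are concentration estimates for the matching of two samples \cite{DMT,GKT}. As far as we know, the order of the variance and the limit law in dimension three were open for every $p\neq2$.

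The quadratic cost is special because the Monge--Amp\`ere equation linearises to the Poisson equation, with an explicit coefficient \cite{CLPS,AST}. For other exponents, the same formal computation gives a nonlinear equation of $p'$-Laplace type, with $p'=p/(p-1)$. That equation does govern the mean cost in dimension two \cite{AVT,AGGT}.

In this article we show that the fluctuations in dimension three obey a different mechanism. They are produced by a weak macroscopic flux, which has to cross the random tessellation formed by the optimal cells. For every $p>1$, this tessellation responds linearly, like an electrical network. As a result, for the uniform distribution on $\T^3=\R^3/\Z^3$,
\begin{equation}\label{intro}
n^{(p+1)/3}\Big(W_p^p(\mu_n,\mu)-\E W_p^p(\mu_n,\mu)\Big)\ \Longrightarrow\ a_p\sum_{j\in\Z^3\setminus\{0\}}\frac{N_j^2-1}{4\pi^2|j|^2},
\end{equation}
where the $N_j$ are independent standard Gaussian variables and $0<a_p<\infty$.

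The proof has two main ingredients. The first is a bound of optimal order on the Kantorovich potential (Proposition \ref{P1}). We obtain it by adding an auxiliary noise to the reference measure at a single scale, and applying the Efron--Stein inequality to the part of the cost which is linear in that noise. No regularity theory for transport maps is needed. The second is a homogenisation theorem for the response of the potential to a smooth perturbation (Proposition \ref{P2}). There, an exact divergence identity shows that the effective conductivity is finite.

Several ideas are borrowed. Combining the Efron--Stein inequality with potentials is due to del Barrio and Loubes \cite{dBL}, and is close to the variance estimates of Gloria and Otto \cite{GO}. The stationary optimal allocation was constructed by Huesmann and Sturm \cite{HS}; see \cite{HW} for its relation to finite volume problems. The second variation in semi-discrete transport is computed in \cite{KMT,GKL}. The scheme of Section \ref{S:P2} is that of variational and two-scale stochastic homogenisation \cite{DM,BMW}. We prove the versions of these facts that we need.

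Section \ref{S2} states the results. Section \ref{S3} contains the estimates on potentials, Section \ref{S4} the homogenisation, and Section \ref{S5} the proof of the theorem. The classical results that we use are listed in the appendix.

Positive constants $c,C$ may vary from one occurrence to the next. They depend on $p$ and on auxiliary parameters that have been fixed, but never on $n$.

\section{Statement of the results}\label{S2}

From now on, $\mu$ is the uniform distribution on $\T^3$, with its flat distance. The Green function $G(x)=\sum_{j\ne0}e^{2\pi i j\cdot x}/(4\pi^2|j|^2)$ of $\T^3$ is square integrable. Put
$$
\Gamma_n=\frac1n\sum_{i\ne i'}G(X_i-X_{i'}),\qquad \Gamma=\sum_{j\in\Z^3\setminus\{0\}}\frac{N_j^2-1}{4\pi^2|j|^2}.
$$

\begin{theorem}\label{T}
For every $p>1$ there exists $a_p\in(0,\infty)$ such that
$$
\lim_{n\to\infty}\E\Big[\Big(n^{(p+1)/3}\big(W_p^p(\mu_n,\mu)-\E W_p^p(\mu_n,\mu)\big)-a_p\Gamma_n\Big)^2\Big]=0 .
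$$
In particular \eqref{intro} holds, jointly for finitely many exponents with the same variables $N_j$, and
$$
\lim_{n\to\infty}n^{2(p+1)/3}\Var\big(W_p^p(\mu_n,\mu)\big)=\frac{a_p^2}{8\pi^4}\sum_{j\in\Z^3\setminus\{0\}}|j|^{-4}.
$$
\end{theorem}

The limit $\beta_p=\lim n^{p/3}\E W_p^p(\mu_n,\mu)$ exists and is positive (see Lemma \ref{L6}). The delta method then shows that the distance itself fluctuates at a scale which does not depend on $p$.

\begin{corollary}
For every $p>1$,
$$
n^{2/3}\Big(W_p(\mu_n,\mu)-\big(\E W_p^p(\mu_n,\mu)\big)^{1/p}\Big)\ \Longrightarrow\ \frac{a_p}{p\,\beta_p^{1-1/p}}\,\Gamma .
$$
\end{corollary}

\begin{remark}
We have $a_p=1/(2\sigma)$, where $\sigma$ is the effective conductivity defined in \eqref{sigma}. For $p=2$, affine functions are harmonic for the network, which gives $\sigma=1/2$ and $a_2=1$. The quadratic case should be credited to \cite{FM}.
\end{remark}

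\begin{remark}
The upper tail of $\Gamma$ is exponential. Hence no sub-Gaussian inequality around the mean can hold with a variance factor of the same order as the variance. The theorem also shows that the costs associated with different exponents are asymptotically perfectly correlated.
\end{remark}

\begin{remark}
We do not obtain the limit law for $p=1$, because the constant in \eqref{mono} then vanishes. The upper bound survives. For $p=1$ the potentials are $1$-Lipschitz and opposite to each other, so Lemmas \ref{L1} and \ref{L2} are not needed. The rest of Section \ref{S3} applies with $R$ replaced by $1$ in the bounds, and gives $\Var(W_1(\mu_n,\mu))\le Cn^{-4/3}$. We do not treat dimension four, domains with boundary, or non-uniform densities.
\end{remark}

\section{Estimates on the potentials}\label{S3}

\subsection{Preliminary results}

Fix $p>1$ and put $\gamma=1/(2p)$ and $\cc(z)=|z|^p$. We assume that $n$ is large, and dilate the torus by $L=n^{1/3}$. Thus $X=(X_1,\dots,X_n)$ is now a uniform sample in $\T=\R^3/L\Z^3$, which has volume $n$. Let $m=\sum_i\delta_{X_i}$, and let $\cX\subset\R^3$ be the corresponding periodic set. Functions on $\T$ are viewed as periodic functions on $\R^3$. We write
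$$
\langle f\rangle=\frac1n\int_\T f,\qquad \|f\|_q=\langle|f|^q\rangle^{1/q},\qquad \cN(f)=\big(\E\|f\|_2^2\big)^{1/2},\qquad \hat f(k)=\langle fe^{-ik\cdot x}\rangle\quad(k\in\tfrac{2\pi}L\Z^3),
$$
and $\avg_A$ denotes an average over $A$.

Fix a smooth radial probability density $\eta$ supported in the unit ball. Put $\eta_\ell=\ell^{-3}\eta(\cdot/\ell)$, $f_\ell=f*\eta_\ell$ and $P_\ell f=f_\ell-f_{2\ell}$. The Fourier transform of $\eta$ stays away from $1$ outside the unit ball, so
\begin{equation}\label{high}
\sum_{|k|\ge1/\ell}|\hat f(k)|^2\le C\|f-f_\ell\|_2^2 .
\end{equation}
A \emph{dyadic scale} is a number $L2^{-j}\in[1,L]$ with $j$ an integer.

A density $\rho=1+\dv v$ is \emph{admissible} if $v$ is smooth and periodic and $\|v\|_{C^1}:=\sup|v|+\sup|\nabla v|\le1/100$. Let $F(X,\rho)$, or $F(\rho)$, be the optimal cost of transporting $\rho\,dx$ to $m$. In terms of the original sample, $F(1)=L^{3+p}W_p^p(\mu_n,\mu)$.

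By Kantorovich duality there are periodic functions $\phi,\psi$ with $\langle\phi\rangle=0$ such that
\begin{equation}\label{pot}
\phi(x)=\min_{y\in\cX}\big(\cc(x-y)-\psi(y)\big),\qquad \psi(y)=\min_{x\in\R^3}\big(\cc(x-y)-\phi(x)\big),\qquad F(\rho)=\int\phi\rho+\int\psi\,dm .
\end{equation}
The first minimum is attained at a unique point $T(x)$ for almost every $x$, and $T$ is the optimal map. Since $\nabla\phi(x)=\nabla\cc(x-Tx)$, the potential $\phi$ is unique. When necessary we denote it by $\phi^\rho$. Put
$$
s(x,y)=\cc(x-y)-\phi(x)-\psi(y)\ge0 .
$$
The \emph{cell} of $y\in\cX$ is $C_y=\{x:s(x,y)=0\}$. Let $R(x)=\max\{|x-y|:x\in C_y\}$, so that $|\nabla\phi|=pR^{p-1}$ almost everywhere. Let $R^*$ be the smallest $\frac14$-Lipschitz majorant of $R$.

\begin{lemma}\label{L1}
(a) We have $0\le-\psi-\phi\le C(R^*)^p$, and the minimum defining $\psi(x)$ is attained within distance $CR^*(x)$ of $x$. Moreover $s(x,y)\ge c|x-y|^p$ whenever $|x-y|\ge CR^*(x)$.

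(b) For $q\ge1$, we have $\|R^*\|_q\le C\|R\|_q$ and $(\sup R)^{q+3}\le Cn\|R\|_q^q$.
\end{lemma}

\begin{proof}
With $r=|x-y|$, we have $|\phi(x)-\phi(y)|\le pr(R^*(x)+r/4)^{p-1}$. Since $p<4^{p-1}$, this is at most $(1-c)r^p$ if $r\ge CR^*(x)$, and at most $CR^*(x)^p$ otherwise. Together with $\psi\le-\phi$, this proves (a).

Let $x\in C_y$ and $r=|x-y|$, and let $x'\in C_{y'}$ be within distance $\varepsilon r$ of $(x+y)/2$. Then $r^p\le\cc(x-y')+\cc(x'-y)$, because $s(x,y')+s(x',y)\ge0$. If $|x'-y'|\le\varepsilon r$, we get $1\le2(1/2+2\varepsilon)^p$, which is false for small $\varepsilon$. Hence $R\ge\varepsilon r$ on a ball of radius $\varepsilon r$ centred at $(x+y)/2$. As $R\le L$, this gives the second bound in (b). It also shows that $(R^*)^{q/2}$ is at most a constant times the Hardy--Littlewood maximal function of $R^{q/2}$, which gives the first.
\end{proof}

The letter $Z$ will denote a random variable $Z\ge1$ which depends on $X$ but not on the admissible density, and which satisfies $\sup_n\E Z^q<\infty$ for all $q$. Like $C$, it may change from one occurrence to the next.

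An admissible $\rho$ is the image of Lebesgue measure under the flow of $-v/(1+t\dv v)$, $0\le t\le1$, which moves points by less than $1$. By \eqref{A1}, for each fixed $q$ there is therefore a coupling $\pi_0$ of $\rho\,dx$ and $m$ such that
\begin{equation}\label{ref}
\int R_0^{\,q}\,d\pi_0\le Zn,\qquad\text{where }R_0(x,y)=d(x,y).
\end{equation}

\subsection{Moment inequalities}

The next lemma contains inequalities of Moser and Caccioppoli type.

\begin{lemma}\label{L2}
For $q\ge1$, $\varepsilon>0$ and every admissible $\rho$,
$$
\|\phi\|_q\le ZL,\qquad \|R^p\|_1\le Z,\qquad \|R^p\|_2^2\le Z(1+\|\phi\|_2),\qquad \sup R^p\le ZL^{1+\varepsilon}.
$$
Moreover $\avg_{B(z,\ell)}R^p\le Z(L/\ell)^{p'+\varepsilon}$ for all $z$ and all $1\le\ell\le L$.
\end{lemma}

\begin{proof}
Let $q\ge0$ and $\Phi(t)=\int_0^t|r|^qdr$. For $r\ge0$, the difference $\Phi(t)-\Phi(t-r)$ is comparable to $r(|t|+r)^q$. We have $-\psi(y)\ge\phi(x)-\cc(x-y)$, with equality for $y=Tx$. Computing $\int\Phi(\phi)\rho-\int\Phi(-\psi)dm$ with the optimal coupling and with $\pi_0$, we get
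\begin{equation}\label{moser}
\big\langle R^p(|\phi|+R^p)^q\big\rangle\le\frac Cn\int R_0^p(|\phi(x)|+R_0^p)^q\,d\pi_0\le Z\big(1+\|\phi\|_{q_1}^q\big)
\end{equation}
for any $q_1>q$, by H\"older's inequality and \eqref{ref}. The choices $q=0$ and $q=1$ give the second and third bounds.

Inequality \eqref{moser} still holds if we add a constant to $\phi$ so that its median is $0$. Poincar\'e's inequality in $\mathbb L^{p'}$, applied to $\phi|\phi|^{q/p'}$, then gives
$$
\|\phi\|_{q+p'}^{q+p'}\le CL^{p'}\langle R^p|\phi|^q\rangle\le ZL^{p'}\big(1+\|\phi\|_{q+p'}^q\big).
$$
This proves the first bound. Returning to \eqref{moser}, we find $\langle R^{p(q+1)}\rangle\le ZL^q$. The fourth bound follows from Lemma \ref{L1}(b) by taking $q$ large.

For the last assertion, suppose first that $\ell\le\sup R$. The fourth bound with a small exponent $\delta$ gives $L/\ell\ge Z^{-1}L^{1/p'-\delta/p}$. Hence $\sup R^p\le ZL^{1+\delta}\le Z(L/\ell)^{p'+\varepsilon}$ if $\delta$ is small enough.

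Suppose now that $\ell\ge\sup R$, and let $\chi=(1+d(\cdot,z)/\ell)^{-4}$ on $\T$. The integral of
$$
\chi(x)\phi(x)+\chi(y)\psi(y)=\chi(y)(\phi(x)+\psi(y))+(\chi(x)-\chi(y))\phi(x)
$$
is the same under the optimal coupling and under $\pi_0$. With $t=d(x,y)$, we have $|\chi(y)/\chi(x)-1|\le(1+t/\ell)^4-1$, and $\chi(Tx)\ge\chi(x)/16$. Therefore
$$
c\int\chi R^p\le\frac1\ell\int\chi|\phi|R+\int\chi(x)\Big((1+R_0)^{p+4}+\frac{|\phi(x)|}{\ell}(1+R_0)^4\Big)d\pi_0 .
$$
By Young's inequality,
$$
\int\chi R^p\le C\int\chi\,(|\phi|/\ell)^{p'}+C\int\chi(x)(1+R_0)^{5p}d\pi_0 .
$$
H\"older's inequality with a large exponent $q$ bounds the right-hand side by $Z\ell^3(L/\ell)^{p'+3/q}$.
\end{proof}

Let $\mathsf n(x)$ be the number of points of $\cX$ in $B(x,2)$. It is a binomial variable, and $\|\mathsf n\|_q\le Z$ for each $q$. For $1\le\ell\le L$ put
$$
\kappa_\ell(x)=\avg_{B(x,6\ell)}\big(1+\mathsf n+R^{(p-2)_+}+R^{p-1}/\ell\big).
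$$
Lemma \ref{L2} and H\"older's inequality give
\begin{equation}\label{kappa}
\|\nabla\phi\|_2\le ZL^{1/2-\gamma},\qquad \|\kappa_\ell\|_{p'}\le Z,\qquad \sup\kappa_\ell\le Z(L/\ell)^{1-\gamma}.
\end{equation}
For the last bound we used that $p'(p-2)/p<1-\gamma$ and that $\sup R^{p-1}\le ZL^{1-\gamma}$.

\subsection{Stability inequalities}

Consider a second problem $(X',\rho')$, whose objects carry a prime. Put $V=\phi-\phi'$, $u=\psi'-\psi$ and $e(x)=s'(x,Tx)\ge0$. From \eqref{pot},
\begin{equation}\label{D}
\cD:=\int e\,\rho+\int s(x,T'x)\rho'(x)dx=\int u\,d(m'-m)-\int V(\rho'-\rho).
\end{equation}
In particular $\langle e\rangle\le2\cD/n$. Let $\omega_\ell(x)$ be the oscillation of $V_\ell$ on $B(x,2\ell)$, and let $\bar e_\ell(x)=\avg_{B(x,6\ell)}e$. Writing $P_\ell V=(V_\ell-V_\ell*\eta_{2\ell})+(V_{2\ell}*\eta_\ell-V_{2\ell})$, we see that
\begin{equation}\label{LP}
|P_\ell V|\le\omega_\ell+\omega_{2\ell},\qquad |V_L|\le\omega_L .
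\end{equation}

\begin{lemma}\label{L3}
For $|h|\le1$, $0<|k|\le1$, $0<t\le1$ and $1\le\ell\le L$,
\begin{gather}
\|V(\cdot+h)-V\|_1\le2\langle e\rangle+Z|h|^2,\qquad |\hat V(k)|\le Z|k|^{-1}\big(t+\langle e\rangle/t\big),\label{glob}\\
\omega_\ell\le C\ell\big(\sqrt{\kappa_\ell\,\bar e_\ell}+\bar e_\ell\big).\label{loc}
\end{gather}
\end{lemma}

\begin{proof}
Put $y=T(x+h)$ and $S_h(x)=s(x,y)\ge0$. The identity $s'(x,y)-s(x,y)=V(x)-u(y)$, used at $x$ and at $x+h$, gives
\begin{equation}\label{incr}
V(x+h)-V(x)\le e(x+h)+S_h(x).
\end{equation}
With $z=x+h-y$, we have almost everywhere
$$
S_h(x)=\big[\cc(z-h)-\cc(z)+h\cdot\nabla\cc(z)\big]+\big[\phi(x+h)-\phi(x)-h\cdot\nabla\phi(x+h)\big].
$$
The first bracket is at most $C|h|^2(|z|+|h|)^{p-2}\le C|h|^2(1+|z|^{(p-2)_+}+1/|z|)$. Here $|z|\ge d(x+h,\cX)$, and the integral of $1/d(\cdot,\cX)$ over $B(x,1)$ is at most $C(1+\mathsf n(x))$. The second bracket has mean zero on $\T$. Its integral against a smooth function $\chi$ equals
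$$
\int_0^1\!\!\int\big(\chi(x-th)-\chi(x-h)\big)\,h\cdot\nabla\phi(x)\,dx\,dt .
$$
Consequently $\langle S_h\rangle\le Z|h|^2$, and $S_h*\eta_\ell\le C|h|^2\kappa_\ell(x)$ on $B(x,2\ell)$.

The left-hand side of \eqref{incr} has mean zero, so the first bound in \eqref{glob} follows. The second follows from the first with $h=tk/|k|$.

Finally, convolve \eqref{incr} with $\eta_\ell$, and join two points of $B(x,2\ell)$ by $J\ge4\ell$ equal steps. This gives $\omega_\ell\le C(J\bar e_\ell+\ell^2\kappa_\ell/J)$. Optimising in $J$ proves \eqref{loc}.
\end{proof}

\begin{lemma}\label{L4}
Assume that $X'=X$ and that $\rho'-\rho=\dv v$, with $\|v\|_{C^1}\le\tau\le1/50$. Then $\cD\le Zn\tau^2$. For every dyadic scale $\ell\le L/2$, with $\mathbb G=\ell\Z^3/L\Z^3$,
$$
\avg_{z\in\mathbb G}P_\ell V(z)^2\le Z\tau^2\ell^2(L/\ell)^{1-\gamma},\qquad
\|V-V_\ell\|_2^2\le Z\big(\tau^2\ell^2(L/\ell)^{1-\gamma}+L^{1-2\gamma}\big).
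$$
\end{lemma}

\begin{proof}
By \eqref{D}, $\cD/n=\langle\nabla V\cdot v\rangle$. Replace each partial derivative of $V$ by a difference quotient of step $t$. The error is at most $Ct\tau\|\nabla V\|_1\le Zt\tau$. By \eqref{glob}, $\cD/n\le12\tau\cD/(nt)+Zt\tau$, and we take $t=24\tau$.

Now cut the segment $[\rho,\rho']$ into $J$ equal steps. For each step, $\langle e\rangle\le Z\tau^2/J^2$. By \eqref{loc} and \eqref{kappa}, the quadratic mean of the corresponding $\omega_r$ is at most
$$
Zr(L/r)^{(1-\gamma)/2}\tau/J+O(J^{-2}).
$$
This holds over $\T$ for all $r$, and over $\mathbb G$ for $r\in\{\ell,2\ell\}$. Add up the steps, let $J\to\infty$ and use \eqref{LP}. This gives the first inequality, and a bound on $\|P_rV\|_2$. Sum that bound over the dyadic scales $r<\ell$. For the smallest dyadic scale $r$, use $\|V-V_r\|_2\le2\|\nabla V\|_2$ and \eqref{kappa}. This gives the second inequality.
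\end{proof}

From now on, $X'$ is obtained from $X$ by replacing $X_1$ with an independent copy $X_1'$.

\begin{lemma}\label{L5}
For a deterministic admissible density $\rho=\rho'$,
$$
F(X',\rho)-F(X,\rho)=\phi'(X_1)-\phi(X_1')+\Xi,\qquad\text{where}\quad \E\,\Xi^2\le C(1+\cN(\phi))\le CL .
$$
\end{lemma}

\begin{proof}
By \eqref{D}, $\cD=u(X_1')-u(X_1)$. By duality,
\begin{equation}\label{sand}
0\le F(X',\rho)-F(X,\rho)-\psi(X_1')+\psi(X_1)\le\cD .
\end{equation}
Let $\ell_0$ be a dyadic scale in $[A,2A]$, where $A$ is a large constant, and put $\mathsf R=(1+R^*+R'^*)^p$. By Lemma \ref{L1}, $|u-V_{\ell_0}|\le C\mathsf R$. Since $\bar e_\ell\le C\cD/\ell^3$, \eqref{LP} and \eqref{loc} give
$$
|V_{\ell_0}|\le C\sum_{\ell\ge\ell_0}\Big(\ell^{-1/2}(\kappa_\ell+\cD)+\ell^{-2}\cD\Big)\le\frac\cD4+C\sum_\ell\ell^{-1/2}\kappa_\ell ,
$$
where the sums are over dyadic scales. By symmetry, the same holds with $\kappa'_\ell$. We use the first version at $X_1'$ and the second at $X_1$, and absorb $\cD$. With \eqref{sand} and Lemma \ref{L1}(a), we obtain
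$$
|\Xi|\le C\Big(\mathsf R(X_1)+\mathsf R(X_1')+\sum_\ell\ell^{-1/2}\big(\kappa_\ell(X_1')+\kappa_\ell'(X_1)\big)\Big).
$$
The point $X_1'$ is independent of $X$, and $X_1$ is independent of $X'$. Moreover, by exchangeability and since $R^*(Tx)\le\frac54R^*(x)$,
$$
\E R^*(X_1)^{2p}=\E\langle\rho\,(R^*\circ T)^{2p}\rangle\le C\,\E\langle(R^*)^{2p}\rangle ,
$$
and the same holds for $R'^*(X_1')$. Thus $\E\,\Xi^2\le C(1+\E\|R^p\|_2^2)$ by Lemma \ref{L1}(b). We conclude with Lemma \ref{L2}.
\end{proof}

\subsection{The size of the potential}

\begin{proposition}\label{P1}
Let $\rho=1$. For every dyadic scale $\ell$, we have $\cN(\phi-\phi_\ell)^2\le CL(\ell/L)^{\gamma/2}$. In particular $\cN(\phi)^2\le CL$.
\end{proposition}

\begin{proof}
The last assertion follows from the first and \eqref{high}. For $\ell\le L^{3\gamma/4}$, the first follows from $\cN(\phi-\phi_\ell)\le\ell\,\cN(\nabla\phi)$ and \eqref{kappa}. By summation over scales, it remains to prove
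\begin{equation}\label{goal}
\cN(P_\ell\phi)^2\le CL(\ell/L)^{\gamma/2}\qquad\text{for dyadic }\ \tfrac12L^{3\gamma/4}\le\ell\le L/2 .
\end{equation}

Let $K=(L/\ell)^{\gamma/4}$ and $\mathbb G=\ell\Z^3/L\Z^3$. Let $(\epsilon_z)_{z\in\mathbb G}$ be independent, uniform on $[-1,1]$, and independent of $X$. Consider the periodic density
$$
\rho_\epsilon=1+K\ell^{3/2}\sum_z\epsilon_z(\eta_\ell-\eta_{2\ell})(\cdot-z).
$$
The function $\eta-\eta_2$ is the divergence of a smooth compactly supported field. Hence $\rho_\epsilon=1+\dv v$ with $\|v\|_{C^1}\le CK\ell^{-1/2}$, and $\rho_\epsilon$ is admissible for large $n$. Write $\phi^\epsilon$ for its potential. Lemma \ref{L4} gives
\begin{equation}\label{comp}
\avg_{z\in\mathbb G}P_\ell(\phi^\epsilon-\phi)(z)^2+\sum_{|k|\ge1/\ell}|\hat\phi^\epsilon(k)-\hat\phi(k)|^2\le ZK^2L(\ell/L)^\gamma .
\end{equation}

\medskip\noindent$\bullet$ \emph{The variance of $\phi^\epsilon$ with respect to $\epsilon$.} Compare $\epsilon$ with $\epsilon+\delta$, and let $|\delta|$ be the Euclidean norm of $\delta$. Put $\kappa^*=Z(L/\ell)^{1-\gamma}$. For $r\in\{\ell,2\ell\}$ we have $\sum_z\bar e_r(z)\le C\cD/\ell^3$. By \eqref{D}, \eqref{LP} and \eqref{loc},
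$$
\cD=-K\ell^{3/2}\sum_z\delta_zP_\ell V(z)\le CK|\delta|\big(\ell\sqrt{\kappa^*\cD}+\ell^{-1/2}\cD\big).
$$
For small $\delta$, this gives $\cD\le CK^2\ell^2\kappa^*|\delta|^2$. By \eqref{glob}, for $0<|k|\le1$ the map $\epsilon\mapsto\hat\phi^\epsilon(k)$ is therefore Lipschitz, with constant $ZK\ell\sqrt{\kappa^*/n}\,/|k|$.

Apply Poincar\'e's inequality on the cube $[-1,1]^{\mathbb G}$, whose constant does not depend on the dimension. Since $\sum_{0<|k|<1/\ell}|k|^{-2}\le Cn/\ell$,
$$
\sum_{0<|k|<1/\ell}\Var_\epsilon\hat\phi^\epsilon(k)\le ZK^2\ell\kappa^*\le ZK^2L(\ell/L)^\gamma .
$$
The other frequencies are controlled by \eqref{comp}. Hence
\begin{equation}\label{vareps}
\E\langle\Var_\epsilon\phi^\epsilon\rangle\le CL .
\end{equation}

\medskip\noindent$\bullet$ \emph{The part of the cost which is linear in $\epsilon$.} Put $Y_z(X)=\E_\epsilon[\epsilon_zF(X,\rho_\epsilon)]$. By the Efron--Stein and Bessel inequalities, then by Lemma \ref{L5} and \eqref{vareps},
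\begin{equation}\label{varY}
\sum_z\Var(Y_z)\le\frac n6\,\E\Var_\epsilon\big(F(X',\rho_\epsilon)-F(X,\rho_\epsilon)\big)\le Cn\big(\E\langle\Var_\epsilon\phi^\epsilon\rangle+L\big)\le CnL .
\end{equation}
The function $F$ is convex in $\rho$, and $\phi^\rho$ is a subgradient. Thus $\partial F/\partial\epsilon_z=K\ell^{3/2}P_\ell\phi^\epsilon(z)$ almost everywhere. Integrating by parts in $\epsilon_z$,
$$
Y_z=K\ell^{3/2}\,\E_\epsilon\Big[\frac{1-\epsilon_z^2}2P_\ell\phi^\epsilon(z)\Big]=K\ell^{3/2}\Big(\frac13P_\ell\phi(z)+r_z\Big),
$$
where $\avg_z\E r_z^2\le CK^2L(\ell/L)^\gamma$ by \eqref{comp}.

By translation invariance, $P_\ell\phi(z)$ is centred and has variance $\cN(P_\ell\phi)^2$. Averaging over the $n/\ell^3$ points of $\mathbb G$ and using \eqref{varY}, we get
$$
\cN(P_\ell\phi)^2\le C\big(K^{-2}L+K^2L(\ell/L)^\gamma\big).
$$
With our choice of $K$, this is \eqref{goal}.
\end{proof}

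\section{The response to a smooth perturbation}\label{S4}

Let $\bar g$ be a real trigonometric polynomial on $\T^3$ with mean zero, and let $\bar w=(-\Delta)^{-1}\bar g$. Put
\begin{equation}\label{gw}
g=L^{-3/2}\bar g(\cdot/L),\qquad w=(-\Delta)^{-1}g=L^{1/2}\bar w(\cdot/L).
\end{equation}
The density $1+g$ is admissible for large $n$. The purpose of this section is to prove the following result.

\begin{proposition}\label{P2}
There exists $\sigma\in(0,\infty)$, depending only on $p$, such that for every $\bar g$,
$$
\cN\big(\phi^{1+g}-\phi^1-w/\sigma\big)=o(L^{1/2}).
$$
\end{proposition}

Throughout the section, $\phi,\psi,s,T$ refer to the density $1$.

\subsection{The local limit}

\begin{lemma}\label{L6}
The pair $(\cX,\phi-\phi(0))$ converges in law, for the vague and locally uniform topologies. In the limit, $\cX$ is a Poisson process of intensity one, and $\phi-\phi(0)$ is a translation-equivariant measurable function of $\cX$. The first two formulas in \eqref{pot} hold, and all cells have volume one. Lemma \ref{L1}(a) holds with a stationary $\frac14$-Lipschitz function $R^*$ such that $\E R^*(0)^p<\infty$. Finally, $\E F(1)/n\to\beta_p=\E|T(0)|^p$.
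\end{lemma}

\begin{proof}
We have $\E R^*(0)^p\le C$ and $|\nabla\phi|\le p(R^*)^{p-1}$. So the laws of $(\cX,\phi-\phi(0),R^*)$ are tight, and they are stationary. By Lemma \ref{L1}(a), both minima in \eqref{pot} are local, so these formulas pass to any subsequential limit. Ties occur on a null set, so the volumes of the cells pass to the limit too. Also $\E\nabla\phi=0$ in the limit, by uniform integrability.

Take two subsequential limits, indexed by $1$ and $2$, along which $\E F(1)/n$ tends to $\beta^1$ and $\beta^2$. By Fatou's lemma, $\E|T^i(0)|^p\le\beta^i$. Realise the two limits with the same $\cX$, independently given $\cX$. The joint law is stationary. We claim that
\begin{equation}\label{uniq}
\E\,s^1(0,T^2(0))\le\E|T^2(0)|^p-\beta^1 .
\end{equation}
The claim and the symmetric inequality give $\beta^1=\beta^2=\E|T^i(0)|^p$ and $T^1=T^2$ almost everywhere. Hence $\nabla\phi^1=\nabla\phi^2$. This proves both that the limit is unique and that it is a function of $\cX$.

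To prove \eqref{uniq}, fix $r\ge1$ and put $\Psi_r=\psi+\phi_r$. Note that $\Psi_r\le r^p$. In finite volume,
$$
F(1)=\int\Psi_r\,dm-\int\phi\,(m*\eta_r-1).
$$
The last integral is at most $n\|\nabla\phi\|_{p'}\|\nabla\Delta^{-1}(m*\eta_r-1)\|_p$ in absolute value. At each point, the field $\nabla\Delta^{-1}(m*\eta_r-1)$ is a sum of $n$ independent centred terms. The $i$-th term is bounded by $C(r+t_i)^{-2}$, where $t_i$ is the distance from that point to $X_i$. By Rosenthal's inequality, the expectation of the last integral is therefore $O(nr^{-1/2})$. Since $\Psi_r$ is bounded above, Fatou's lemma gives in the limit
$$
\E\sum_{y\in\cX\cap[0,1)^3}\Psi^1_r(y)\ge\beta^1-Cr^{-1/2}.
$$
Put $y=T^2(0)$. The cells of $T^2$ have volume one, so by stationarity the left-hand side equals $\E\Psi_r^1(y)$. Now
$$
s^1(0,y)=|y|^p-\Psi_r^1(y)+\big(\phi_r^1(0)-\phi^1(0)\big)+\big(\phi^1_r(y)-\phi_r^1(0)\big).
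$$
The first bracket is centred. It remains to check that the mean of the second tends to $0$ as $r\to\infty$.

On $\{|y|>r\}$, this bracket is bounded by the integrable variable $C|y|(R^{*1}(0)+|y|)^{p-1}$, so this event contributes $o(1)$. On $\{|y|\le r\}$, conditional independence allows us to replace $\nabla\phi^1$ by $f=\E[\nabla\phi^1\mid\cX]$. This is a centred ergodic field with a moment of order $p'$. The contribution is at most $\E[\,|y|\sup_{B(0,r)}|f_r|\,]$, which tends to $0$ by H\"older's inequality and \eqref{A3}.
\end{proof}

On a fixed ball, the law of the binomial process converges to the Poisson law in total variation. We may therefore couple them so that they agree on each ball with probability tending to one. The limiting potential is a function of $\cX$, so the potentials then converge locally uniformly in probability, up to additive constants.

\subsection{The conductances}

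For a function $u$ on $\cX$, define a nonnegative function and a measure on $\R^3$ by
$$
\se[u](x)=\max_{y\in\cX}\big(u(y)-s(x,y)\big)-u(Tx),\qquad
\cQ[u]=\sum_{\{y,y'\}}\frac{(u(y)-u(y'))^2}{|\nabla\cc(x-y)-\nabla\cc(x-y')|}\,\cH^2\big|_{C_y\cap C_{y'}} .
$$
Here $\cH^2$ is the surface measure. These definitions make sense for any points and any weights $\psi(y)$.

\begin{lemma}\label{L7}
Consider finitely many distinct points $y_i$ with weights $\psi_i$, and put $f_i=\cc(\cdot-y_i)-\psi_i$. Assume that the set $\Sigma$ where three of the $f_i$ coincide satisfies $\cH^2(\Sigma)=0$. This holds if no three points are collinear. Let the points, the weights and a vector $u^\tau$ depend on $\tau$, and converge to $(y_i)$, $(\psi_i)$ and $u$ as $\tau\to0$. Then, for every continuous $\chi$ with compact support,
$$
\tau^{-2}\int\chi\,\se[\tau u^\tau]\,dx\longrightarrow\frac12\int\chi\,d\cQ[u].
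$$
\end{lemma}

\begin{proof}
Each $f_i-f_j$ is $C^1$, and its gradient does not vanish because $\nabla\cc$ is injective. Let $\Pi$ be the plane through three non-collinear points $y_1,y_2,y_3$. Outside $\Pi$, the vectors $\nabla f_1,\nabla f_2,\nabla f_3$ are linearly independent, so $\{f_1=f_2=f_3\}$ is a curve there. On $\Pi$, the vector $\nabla(f_1-f_2)$ is parallel to $\Pi$, so $\{f_1=f_2\}\cap\Pi$ is a curve. This proves the assertion on $\Sigma$.

Away from $\Sigma$, at most two indices compete locally. Near the face between $i$ and $j$, take $f_j-f_i$ as a coordinate $t$. The result there follows from the coarea formula and from $\int_0^\infty(a-t)_+dt=a^2/2$ for $a\ge0$.

In a bounded neighbourhood $O$ of $\Sigma\cap\operatorname{supp}\chi$, we have $\se[\tau u^\tau]\le C\tau$. Moreover this function vanishes unless two of the $f_i$ differ by at most $C\tau$. So the contribution of $O$ is asymptotically at most $C\sum_{i<j}\cH^2(\{f_i=f_j\}\cap\overline O)$, which can be made arbitrarily small.
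\end{proof}

Let $\cQ_t$ refer to the weights $\psi+tu$, and suppose that the hypothesis on $\Sigma$ holds for all $t$. By Lemma \ref{L7}, the second difference quotients of $t\mapsto\int\chi\,\se[tu]$ converge locally uniformly to $\int\chi\,d\cQ_t[u]$. Hence
\begin{equation}\label{taylor}
\int\chi\,\se[\tau u]\,dx=\int_0^\tau(\tau-t)\int\chi\,d\cQ_t[u]\,dt .
\end{equation}
The hypothesis holds almost surely for the Poisson process. It also holds in finite volume when $u$ is periodic. Indeed, three collinear points are then almost surely copies of the same point, and having equal weights they never tie.

Nearby points may be joined by very large conductances, so we group them. Fix $\delta=1/4$. A \emph{cluster} is a connected component of the graph which joins the points of $\cX$ at distance at most $\delta$. By counting paths, the diameters of clusters have exponential tails. In finite volume, we work on the event $\Omega_n$ that all diameters are at most $L/4$, whose complement has probability at most $Ce^{-cL}$. Let $\tilde y$ be the barycentre of the cluster of $y$.

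Put $q=(2-p)_+$, and fix $\varepsilon_0\in(0,1)$ such that $a:=q+2\varepsilon_0<p$. Let $\sr$ be the smallest $\frac14$-Lipschitz function such that $\sr\ge1+R^*$, and $\sr(y)^{\varepsilon_0}\ge|\tilde y-y|$ for all $y\in\cX$. The exponential tails give $\E\,\sr(0)^p\le C$, in the limit and also on $\Omega_n$.

We say that $u$ is \emph{tame} if, for some constants $A$ and $\varepsilon>0$,
\begin{equation}\label{tame}
|u(y)-u(y')|\le A\,(1+|\tilde y-\tilde y'|)\,\ind_{|y-y'|\ge\varepsilon}.
\end{equation}
Let $\mathcal M_\varepsilon$ be defined like $\cQ[u]$, with $(1+|\tilde y-\tilde y'|)^2\ind_{|y-y'|\ge\varepsilon}$ in the numerator.

\begin{lemma}\label{L8}
Let $\nu$ be either the measure $\mathcal M_\varepsilon$ in the limit, or the measure $\tau^{-2}\se[\tau u]\,dx$ in finite volume, where $u$ is periodic and tame and $0<\tau\le1$. Then, for all $x$,
$$
\nu\big(B(x,\sr(x))\big)\le C\,\sr(x)^{3+a},
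$$
where $C$ depends on $p$, $A$ and $\varepsilon$.
\end{lemma}

\begin{proof}
Let $\mathsf b(z)=|z|^qz$. We claim that, for $|z-z'|\ge\varepsilon$,
\begin{equation}\label{mono}
\big(\mathsf b(z)-\mathsf b(z')\big)\cdot\big(\nabla\cc(z)-\nabla\cc(z')\big)\ge c\,|z-z'|^2 .
\end{equation}
For $p\ge2$ this is classical, the left-hand side being at least $c|z-z'|^p$. For $p<2$, by homogeneity we may assume that $|z|=1$ and $|z'|=t\le1$. Let $\vartheta$ be the angle between them. The left-hand side equals $p(1+t^2-(t^{1+q}+t^{1-q})\cos\vartheta)$, and both sides are affine in $\cos\vartheta$. The case $\cos\vartheta=-1$ is clear. The case $\cos\vartheta=1$ follows from $(1-t^{1+q})(1-t^{1-q})\ge(1-q)(1-t)^2$. So \eqref{mono} holds with $c=p(p-1)$.

Let $T_t$ be the map associated with the weights $\psi+tu$, where $0\le t\le1$. If $x$ belongs to the cell of $y$ for these weights, then \eqref{tame} gives $s(x,y)\le C(|x-y|+\sr(x))$. By Lemma \ref{L1}(a), $|x-y|\le C\sr(x)$.

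Write $z=x-y$ and $z'=x-y'$. The unit normal pointing from the cell of $y$ to the cell of $y'$ has the direction of $\nabla\cc(z)-\nabla\cc(z')$. The field $\mathsf b(x-T_tx)$ has divergence $(3+q)|x-T_tx|^q$ inside the cells. For a smooth $\chi\ge0$ with compact support, the divergence theorem therefore gives
$$
\sum_{\{y,y'\}}\int_{\text{face}}\chi\,\frac{(\mathsf b(z)-\mathsf b(z'))\cdot(\nabla\cc(z)-\nabla\cc(z'))}{|\nabla\cc(z)-\nabla\cc(z')|}\,d\cH^2
=\int\Big((3+q)\chi\,|x-T_tx|^q+\nabla\chi\cdot\mathsf b(x-T_tx)\Big)dx .
$$
All the terms on the left are nonnegative. Let $r=\sr(x_0)$. Choose $\chi$ equal to $1$ on $B(x_0,r)$ and supported in $B(x_0,2r)$, with $0\le\chi\le1$ and $|\nabla\chi|\le C/r$. The right-hand side is then at most $Cr^{3+q}$.

On the faces meeting $B(x_0,2r)$, we have $1+|\tilde y-\tilde y'|\le Cr^{\varepsilon_0}|y-y'|$ whenever $|y-y'|\ge\varepsilon$. By \eqref{mono}, $\int\chi\,d\cQ_t[u]\le Cr^{3+a}$, and we conclude with \eqref{taylor}. The same computation with $t=0$ bounds $\mathcal M_\varepsilon$.
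\end{proof}

A point $x'$ belongs to $B(x,\sr(x))$ for every $x\in B(x',\sr(x')/2)$. Integrating the bound of Lemma \ref{L8} against $\sr(x)^{-3}dx$, we see that $\mathcal M_\varepsilon$ has finite intensity. In finite volume we obtain in the same way
\begin{equation}\label{UI}
\frac1n\E\big[\nu(\T\cap\{\sr>M\});\Omega_n\big]\le C\,\E\big[\sr(0)^a\ind_{\sr(0)>M/2};\Omega_n\big]\le CM^{a-p}.
\end{equation}

\subsection{The effective conductivity}

In this subsection we work with the limit of Lemma \ref{L6}. A \emph{cocycle} is a random function $u$ on $\cX$, defined up to a constant, whose increments are jointly stationary with $\cX$, and such that $U=u\circ T$ satisfies $\E\int_{|x|\le1}|U(x)-U(0)|dx<\infty$. It may depend on additional randomness. We then have $\E[U(x)-U(0)]=\zeta\cdot x$ for some vector $\zeta$, called the \emph{slope} of $u$. Put $\|u\|_\cQ^2=\E\,\cQ[u]([0,1)^3)$.

Let $G_\varepsilon$ be the set of points whose cluster has diameter at most $1/\varepsilon$ and contains no two points at distance less than $\varepsilon$. A \emph{regular mark} is a bounded measurable function $\xi(y)$ of the configuration $\cX-y$ in a fixed ball, which vanishes outside $G_\varepsilon$ for some $\varepsilon\in(0,\delta)$.

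For a regular mark $\xi$, the function $y\mapsto\zeta\cdot\tilde y+\xi(y)$ is a tame cocycle of slope $\zeta$. Its norm is finite by Lemma \ref{L8}. Regular marks form a vector space, so the infimum of the squared norm over $\xi$ is a quadratic form in $\zeta$. This form is invariant under the symmetries of the cube. Hence there is $\sigma\in[0,\infty)$ such that
\begin{equation}\label{sigma}
\inf_{\xi\text{ regular}}\|\zeta\cdot\tilde y+\xi\|_\cQ^2=\sigma|\zeta|^2\qquad\text{for all }\zeta\in\R^3 .
\end{equation}

\begin{lemma}\label{L9}
Every cocycle $u$ of slope $\zeta$ satisfies $\|u\|_\cQ^2\ge\sigma|\zeta|^2$.
\end{lemma}

\begin{proof}
We may assume that the norm is finite. Taking conditional expectations given $\cX$ preserves the slope and does not increase the norm, so we may also assume that $u$ is a function of $\cX$. Then $f=u-\zeta\cdot\tilde y$ has slope zero and finite norm. We must approximate $f$ by regular marks.

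Put $H=(f\circ T)*\eta$ and $H_r=H*\eta_r$. The field $\nabla H$ is ergodic, integrable and centred. By \eqref{A3}, $\sup_{B(0,2r)}|\nabla H_r|\to0$ and $\partial_rH_r(0)\to0$ in $\mathbb L^1$. In particular $(H_r(0)-H(0))/r\to0$ in $\mathbb L^1$.

Let $\mathcal B_r=\{|\nabla H_r|\ge1\}$, and let $[\,\cdot\,]_r$ denote truncation to $[-r,r]$. Define
$$
\xi_r(y)=\min\big(1,d(\tilde y,\mathcal B_r)/r\big)\,\big[f(y)-H_r(\tilde y)\big]_r .
$$
This function is bounded and equivariant. Distinguishing whether the segment $[\tilde y,\tilde y']$ meets $\mathcal B_r$ or not, we find
$$
|\xi_r(y)-\xi_r(y')|\le|f(y)-f(y')|+2|\tilde y-\tilde y'| .
$$
As $r\to\infty$, the increments of $\xi_r$ converge in probability to those of $f$. By dominated convergence, using $\cQ[f]$ and $\mathcal M_\delta$, we get $\|\xi_r-f\|_\cQ\to0$.

Now fix $\xi=\xi_r$. The increments of $\xi\ind_{G_\varepsilon^c}$ tend to $0$ as $\varepsilon\to0$. Inside a cluster they are bounded by those of $\xi$, and between two clusters they are bounded by $2r$. The same two measures show that $\|\xi\ind_{G_\varepsilon}-\xi\|_\cQ\to0$.

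Finally, fix $\varepsilon$. Under the Palm distribution, $\xi$ is the almost sure limit of its conditional expectations given the configuration in large balls. Their products with $\ind_{G_\varepsilon}$ are regular marks. They converge to $\xi\ind_{G_\varepsilon}$ for $\|\cdot\|_\cQ$, by dominated convergence with respect to $\mathcal M_\varepsilon$.
\end{proof}

\subsection{Proof of Proposition \ref{P2}}\label{S:P2}

We may assume that $\bar g\neq0$. Put $\tau=L^{-1/2}$, $\bar v=-\nabla\bar w$ and $I=\int_{\T^3}|\bar v|^2$. Then $g=\dv v$ with $v=\tau\bar v(\cdot/L)$. We use the notation of \eqref{D}, with $\rho=1$, $\rho'=1+g$ and the same sample. Let
$$
B=F(1+g)-F(1)-\int\phi g .
$$
By Lemma \ref{L4}, $0\le B\le\cD\le Zn\tau^2$. Kantorovich duality, with weights written as $\psi+\tau u$, reads
\begin{equation}\label{varB}
B=\max_{u\text{ periodic}}\Big\{-\int\se[\tau u]-\int\big(\tau u\circ T+\se[\tau u]\big)g\Big\}.
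\end{equation}
The maximum is attained at $u_n=(\psi'-\psi)/\tau$. For this function, $\se[\tau u_n]=e$ and $\tau u_n\circ T+e=V$.

Let $\Theta$ be uniform on $\T$ and independent of $X$. Spatial averages can then be written as expectations of quantities seen from $\Theta$.

\medskip\noindent$\bullet$ \emph{Lower bound on $B$.} Fix $\lambda>0$ and $\varepsilon_1>0$. Choose regular marks $\xi=(\xi^1,\xi^2,\xi^3)$ which nearly attain \eqref{sigma} for the three basis vectors. By linearity of orthogonal projections, we can arrange that
$$
\|\zeta\cdot(\tilde y+\xi)\|_\cQ^2\le(\sigma+\varepsilon_1)|\zeta|^2\qquad\text{for all }\zeta .
$$
In \eqref{varB}, take $u=0$ outside $\Omega_n$, and on $\Omega_n$ take
$$
u(y)=-\lambda L\,\bar w(\tilde y/L)+\lambda\,\bar v(\tilde y/L)\cdot\xi(y).
$$
This function is tame, with constants independent of $n$. Seen from $\Theta$, its increments converge to those of $\lambda\bar v(\theta)\cdot(\tilde y+\xi(y))$, where $\theta$ is uniform on $\T^3$ and independent of $\cX$.

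Only the points within distance $C\sr(x)$ of $x$ matter for $\se[\tau u](x)$. So Lemmas \ref{L6} and \ref{L7} give the convergence in law of $\tau^{-2}(\se[\tau u]*\eta)(\Theta)$. These variables are uniformly integrable: they are bounded on $\{\sr(\Theta)\le M\}$ by Lemma \ref{L8}, and the rest is controlled by \eqref{UI}. Therefore
$$
\limsup_n\ \tau^{-2}\E\langle\se[\tau u]\rangle\le\tfrac12(\sigma+\varepsilon_1)\lambda^2I .
$$
Moreover $\sup|g|\le CL^{-3/2}$, and $\E\|u\circ T+\lambda L\bar w(\cdot/L)\|_1\le C$. So the second term in \eqref{varB} has mean $n\tau^2(\lambda I+o(1))$. Letting $\varepsilon_1\to0$, we get
$$
\liminf_n\frac{\E B}{n\tau^2}\ge\big(\lambda-\sigma\lambda^2/2\big)I\qquad\text{for all }\lambda>0 .
$$
The left-hand side is finite, so $\sigma>0$. Taking $\lambda=1/\sigma$,
\begin{equation}\label{lowB}
\liminf_n\frac{\E B}{n\tau^2}\ge\frac I{2\sigma}.
\end{equation}

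\medskip\noindent$\bullet$ \emph{Upper bound on $B$.} For a function $f$, let $Df$ be the vector with coordinates $(f*\eta)(\cdot+\mathbf e_j)-f*\eta$, where $(\mathbf e_j)$ is the canonical basis. We have $-\langle Vg\rangle=\langle\nabla V\cdot v\rangle$. Replacing $\nabla V$ by $DV$ amounts to averaging $v$ over distances at most $2$, which costs at most $C\|\nabla V\|_1\tau/L$. Hence
\begin{equation}\label{upB}
\frac{\E B}{n\tau^2}=\E\Big[\frac{DV(\Theta)}\tau\cdot\bar v(\Theta/L)\Big]-\frac{\E\langle e\rangle}{\tau^2}+o(1).
\end{equation}

Since $\langle e\rangle\le Z\tau^2$, the variables $DV(\Theta)/\tau$ differ from $D(u_n\circ T)(\Theta)$ by $o(1)$ in $\mathbb L^1$. They are uniformly integrable. Indeed, \eqref{loc} gives
$$
|DV|/\tau\le C\sqrt{\kappa_1\,\bar e_1/\tau^2}+C\bar e_1/\tau ,
$$
where $\kappa_1(\Theta)$ is bounded in $\mathbb L^{p'}$ and $\bar e_1(\Theta)/\tau^2$ is bounded in $\mathbb L^1$.

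Next, iterating \eqref{glob} with steps of length at most $\tau$ gives
$$
\E\|u_n\circ T(\cdot+h)-u_n\circ T\|_1\le C(|h|+\tau)\qquad\text{for all }h .
$$
The cells have volume one and their diameters are tight. So the increments of $u_n$ between points near $\Theta$ are tight.

Along a subsequence of any given subsequence, $\Theta/L$ and the triple $(\cX,\phi,u_n)$ seen from $\Theta$ thus converge jointly in law, the functions being taken up to constants. Call the limit $(\theta,\cX,\phi,u)$. Its law is invariant under translations, which leave $\theta$ fixed, and $u$ is a cocycle by Fatou's lemma.

Let $\mathcal I$ be the invariant $\sigma$-field. It contains the information on $\theta$, and it is independent of $\cX$ because the Poisson process is ergodic. Conditionally on $\mathcal I$, the function $u$ is therefore a cocycle over a Poisson process, with slope $\zeta=\E[D(u\circ T)(0)\mid\mathcal I]$.

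The first term in \eqref{upB} converges to $\E[\zeta\cdot\bar v(\theta)]$. For the second, we apply Lemma \ref{L7} in a Skorokhod representation, then Fatou's lemma, then Lemma \ref{L9} conditionally on $\mathcal I$. This gives
$$
\liminf_n\ \tau^{-2}\E\langle e\rangle\ge\tfrac12\|u\|_\cQ^2\ge\tfrac\sigma2\,\E|\zeta|^2 .
$$
Along the subsequence, we thus have
$$
\limsup_n\frac{\E B}{n\tau^2}\le\frac I{2\sigma}-\frac\sigma2\,\E\Big|\zeta-\frac{\bar v(\theta)}\sigma\Big|^2 .
$$
Comparing with \eqref{lowB}, we conclude that $\zeta=\bar v(\theta)/\sigma$ almost surely.

\medskip\noindent$\bullet$ \emph{Conclusion.} By the mean ergodic theorem, $D(u\circ T)*\eta_r(0)\to\zeta$ in $\mathbb L^1$ as $r\to\infty$. By uniform integrability, along the subsequence,
$$
\lim_{r\to\infty}\lim_n\ \tau^{-1}\E\big\|DV*\eta_r-v/\sigma\big\|_1=0 .
$$
Fix $j\in\Z^3\setminus\{0\}$ and let $k=2\pi j/L$. For fixed $r$, the Fourier coefficient of $DV*\eta_r$ at $k$ is $(ik+o(|k|))\hat V(k)$. Also $|\hat V(k)|\le ZL^{1/2}$, by \eqref{glob} with $t=\tau$. Since $v=-\nabla w$, we deduce that
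$$
L^{-1/2}\big(\hat V(k)+\hat w(k)/\sigma\big)\longrightarrow0
$$
in $\mathbb L^1$, and hence in $\mathbb L^2$. The subsequence was arbitrary, so this holds along the whole sequence.

Finally, \eqref{high} and Lemma \ref{L4} give $\E\sum_{|k|\ge1/\ell}|\hat V(k)|^2\le C(\ell+L^{1-2\gamma})$. Taking $\ell=2^{-i}L$ with $i$ large, we get $\cN(V+w/\sigma)=o(L^{1/2})$. As $V=\phi^1-\phi^{1+g}$, the proposition is proved. \qed

\section{Proof of Theorem \ref{T}}\label{S5}

Write $\phi=\phi^1$. Propositions \ref{P1} and \ref{P2} show that $\cN(\phi)$ and $\cN(\phi^{1+g})$ are $O(L^{1/2})$. For both densities, the remainder in Lemma \ref{L5} thus satisfies $\E\,\Xi^2=O(L^{1/2})$.

\medskip\noindent$\bullet$ \emph{The low frequencies of the potential.} With $g$ and $w$ as in \eqref{gw}, put
$$
H(X)=F(X,1+g)-F(X,1)+\frac1\sigma\int w\,dm,\qquad f=\phi^{1+g}-\phi-\frac w\sigma .
$$
By Lemma \ref{L5}, $H(X')-H(X)$ equals $f'(X_1)-f(X_1')$ plus two remainders. The Efron--Stein inequality and Proposition \ref{P2} give
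$$
\Var(H)\le Cn\big(\cN(f)^2+L^{1/2}\big)=o(L^4).
$$
On the other hand,
$$
F(1+g)-F(1)-\int\phi g=\int_0^1\!\!\int(\phi^{1+tg}-\phi)\,g\,dx\,dt .
$$
The inner integral is bounded by $ZL^2$, by \eqref{glob} and Lemma \ref{L4}. By Proposition \ref{P2} and dominated convergence, the right-hand side is the constant $(2\sigma)^{-1}\int wg$, up to an error $o(L^2)$ in $\mathbb L^2$.

Thus the centred variable $\int\phi g+\sigma^{-1}\int w\,dm$ is $o(L^2)$ in $\mathbb L^2$. Take $\bar g(x)=\cos(2\pi j\cdot x)$ and $\bar g(x)=\sin(2\pi j\cdot x)$. With $k=2\pi j/L$ and $\hat m(k)=n^{-1}\sum_ie^{-ik\cdot X_i}$, we obtain, for every fixed $j\neq0$,
\begin{equation}\label{modes}
\E\Big|\hat\phi(k)+\frac{\hat m(k)}{\sigma|k|^2}\Big|^2=o(L).
\end{equation}

\medskip\noindent$\bullet$ \emph{The cost.} Let $J$ be a power of $2$, and put
$$
\mathcal G(x)=\frac1n\sum_{0<|k|<J/L}\frac{e^{ik\cdot x}}{|k|^2},\qquad
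\bar\phi=-\frac1\sigma\sum_i\mathcal G(\cdot-X_i),\qquad
Q(X)=\frac1{2\sigma}\sum_{i\ne i'}\mathcal G(X_i-X_{i'}).
$$
Since $\mathcal G$ is even, $Q(X')-Q(X)=\bar\phi'(X_1)-\bar\phi(X_1')$. By Lemma \ref{L5} and the Efron--Stein inequality,
$$
\Var\big(F(1)-Q\big)\le Cn\big(\cN(\phi-\bar\phi)^2+L^{1/2}\big).
$$
The frequencies $|k|<J/L$ of $\phi-\bar\phi$ are controlled by \eqref{modes}. The others are controlled by \eqref{high} and Proposition \ref{P1}, with $\ell=L/J$. Hence
\begin{equation}\label{final}
\limsup_n\ L^{-4}\Var\big(F(1)-Q\big)\le CJ^{-\gamma/2}.
\end{equation}

Now return to the unit torus, and put $a_p=1/(2\sigma)$. We have $L^{-2}F(1)=n^{(p+1)/3}W_p^p(\mu_n,\mu)$ and $L^{-2}Q=a_p\Gamma_{n,J}$. Here $\Gamma_{n,J}$ is defined like $\Gamma_n$, with $G$ replaced by its projection $G_J$ on the frequencies $2\pi|j|<J$. These $U$-statistics are centred and degenerate, so
$$
\E(\Gamma_n-\Gamma_{n,J})^2\le2\int_{\T^3}(G-G_J)^2 ,
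$$
which tends to $0$ as $J\to\infty$, uniformly in $n$. Together with \eqref{final}, this proves the first assertion of the theorem.

Finally,
$$
\Gamma_{n,J}=\sum_{0<2\pi|j|<J}\frac{\big|n^{-1/2}\sum_ie^{-2\pi ij\cdot X_i}\big|^2-1}{4\pi^2|j|^2}.
$$
By the multivariate central limit theorem, it converges in law to the corresponding partial sum of $\Gamma$. Hence $\Gamma_n$ converges in law to $\Gamma$. Moreover $\Var(\Gamma_n)\to2\int G^2=(8\pi^4)^{-1}\sum_{j\ne0}|j|^{-4}$. The remaining assertions follow. \qed

\appendix

\section{Classical results used in the proofs}

\noindent\textbf{Moments of the cost} \cite{Tal,GT}. For the uniform distribution on $[0,1]^3$, and hence on $\T^3$, and for every $q\ge1$,
\begin{equation}\label{A1}
\E W_q^q(\mu_n,\mu)\le C_q\,n^{-q/3}.
\end{equation}
Since $W_q$ increases with $q$, all the moments of $n^{1/3}W_q(\mu_n,\mu)$ are bounded uniformly in $n$.

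\medskip\noindent\textbf{Efron--Stein inequality} \cite{BLM}. If $H$ is a symmetric square integrable function of $n$ independent and identically distributed variables, then $\Var(H)\le\frac n2\E(H(X')-H(X))^2$.

\medskip\noindent\textbf{Rosenthal inequality} \cite{BLM}. If $\xi_1,\dots,\xi_n$ are independent and centred, and $q\ge2$, then
$$
\E\Big|\sum_i\xi_i\Big|^q\le C_q\Big(\big(\sum_i\E\xi_i^2\big)^{q/2}+\sum_i\E|\xi_i|^q\Big).
$$

\medskip\noindent\textbf{Mean ergodic theorem} \cite{Kr}. Let $f$ be a stationary field on $\R^3$ with a moment of order $q\in[1,\infty)$, and let $\mathcal I$ be the invariant $\sigma$-field. For $\chi\in C_c^\infty$, the variable $\int f(rx)\chi(x)dx$ converges in $\mathbb L^q$ to $\E[f(0)\mid\mathcal I]\int\chi$ as $r\to\infty$. Apply this to $\eta$ and its derivatives, and use the Sobolev embedding. If $f$ is ergodic and centred, we get
\begin{equation}\label{A3}
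\sup_{B(0,2r)}|f*\eta_r|\longrightarrow0\qquad\text{and}\qquad\int f(rx)\chi(x)dx\longrightarrow0\qquad\text{in }\mathbb L^q .
\end{equation}

\begin{thebibliography}{99}\small

\bibitem{AST} L. Ambrosio, F. Stra and D. Trevisan. A PDE approach to a 2-dimensional matching problem. \emph{Probab. Theory Related Fields} 173, 2019.

\bibitem{AVT} L. Ambrosio, F. Vitillaro and D. Trevisan. Sharp PDE estimates for random two-dimensional bipartite matching with power cost function. arXiv:2405.09397, 2024.

\bibitem{AGGT} V. Armegioiu, M. Goldman, F. Grotto and D. Trevisan. Exact asymptotics for the 2D Euclidean random matching problem. arXiv:2609.08717, 2026.

\bibitem{BB} F. Barthe and C. Bordenave. Combinatorial optimization over two random point sets. \emph{S\'eminaire de Probabilit\'es XLV}, 2013.

\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

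\bibitem{BMW} A. Bourgeat, A. Mikeli\'c and S. Wright. Stochastic two-scale convergence in the mean and applications. \emph{J. Reine Angew. Math.} 456, 1994.

\bibitem{CLPS} S. Caracciolo, C. Lucibello, G. Parisi and G. Sicuro. Scaling hypothesis for the Euclidean bipartite matching problem. \emph{Phys. Rev. E} 90, 2014.

\bibitem{DMT} M. D'Achille, F. Mattesini and D. Trevisan. Concentration for random Euclidean combinatorial optimization. arXiv:2602.21851, 2026.

\bibitem{DM} G. Dal Maso and L. Modica. Nonlinear stochastic homogenization and ergodic theory. \emph{J. Reine Angew. Math.} 368, 1986.

\bibitem{DFM} J. Dedecker, A. Fischer and B. Michel. Concentration of the empirical measure in Wasserstein distance: bounds involving the covering dimension. arXiv:2601.11133, 2026.

\bibitem{GKL} F. de Gournay, J. Kahn and L. Lebrat. Differentiation and regularity of semi-discrete optimal transport with respect to the parameters of the discrete measure. \emph{Numer. Math.} 141, 2019.

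\bibitem{dBGM} E. del Barrio, E. Gin\'e and C. Matr\'an. Central limit theorems for the Wasserstein distance between the empirical and the true distributions. \emph{Ann. Probab.} 27, 1999.

\bibitem{dBL} E. del Barrio and J.-M. Loubes. Central limit theorems for empirical transportation cost in general dimension. \emph{Ann. Probab.} 47, 2019.

\bibitem{F} S. Feng. Fluctuations of the quadratic matching cost on the flat torus: dimensions five and higher. arXiv:2610.14304, 2026.

\bibitem{FM} S. Feng and G. Mordant. Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four. arXiv:2609.26597, 2026.

\bibitem{FG} N. Fournier and A. Guillin. On the rate of convergence in Wasserstein distance of the empirical measure. \emph{Probab. Theory Related Fields} 162, 2015.

\bibitem{GO} A. Gloria and F. Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39, 2011.

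\bibitem{GKT} M. Goldman, L. Koch and D. Trevisan. Large-scale regularity theory for optimal $p$-transport maps and application to concentration in the matching problem. arXiv:2611.25660, 2026.

\bibitem{GT} M. Goldman and D. Trevisan. Convergence of asymptotic costs for random Euclidean matching problems. \emph{Probab. Math. Phys.} 2, 2021.

\bibitem{HS} M. Huesmann and K.-T. Sturm. Optimal transport from Lebesgue to Poisson. \emph{Ann. Probab.} 41, 2013.

\bibitem{HW} M. Huesmann and A. Wachtel. Asymptotic transportation cost of the optimal matching subject to different boundary conditions. arXiv:2611.17066, 2026.

\bibitem{KMT} J. Kitagawa, Q. M\'erigot and B. Thibert. Convergence of a Newton algorithm for semi-discrete optimal transport. \emph{J. Eur. Math. Soc.} 21, 2019.

\bibitem{Kr} U. Krengel. \emph{Ergodic Theorems}. De Gruyter, 1985.

\bibitem{Tal} M. Talagrand. The transportation cost from the uniform measure to the empirical measure in dimension $\ge3$. \emph{Ann. Probab.} 22, 1994.

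\bibitem{WB} J. Weed and F. Bach. Sharp asymptotic and finite-sample rates of convergence of empirical measures in Wasserstein distance. \emph{Bernoulli} 25, 2019.

\end{thebibliography}

\end{document}
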